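\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\DeclareMathOperator{\depth}{depth}

\title[Word length in the lower central series]{A superlinear lower bound for word length in the lower central series of a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every nontrivial element of the $n$-th term of the lower central series of a free group has length at least $n^{1.001}$. This answers a question of Elkasapy and Thom. The previous lower bounds were linear in $n$. We deduce a superlinear bound on the self-intersection number of curves deep in the lower central series of a surface with boundary, and a sublinear bound on the number of signature levels needed to determine a reduced lattice path.
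\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a free group with a fixed basis, and let $|w|$ be the length of the reduced word $w$. Put $\gamma_1=F$ and $\gamma_{n+1}=[\gamma_n,F]$. For $w\ne1$, let $\depth(w)$ be the largest $n$ with $w\in\gamma_n$. How short can a word of depth at least $n$ be? Equivalently, what is the girth of the Cayley graph of the free nilpotent group $F/\gamma_n$?

\subsection*{Previous results}
Work of Fox from 1953 \cite{Fox} gives the lower bound $n/2$. Malestein and Putman \cite{MP} improved it to $n$. The best previous bound, $2n$ for $n\geq 2$, was proved by Keren in November 2026 \cite{Ke}. In the other direction, there are nontrivial words in $\gamma_n$ of length $O(n^2)$ \cite{MP}. Elkasapy and Thom \cite{ET} lowered the exponent to $1.4411\ldots$, and Elkasapy \cite{El} lowered it to $1.4404\ldots$.

Elkasapy and Thom left open whether the exponent $1+\varepsilon$ can be achieved for every $\varepsilon>0$ \cite[\S2]{ET}. They asked whether, on the contrary, $\depth(w)\le |w|^{\delta}$ holds for some $\delta<1$ \cite[Question at the end of \S3]{ET}.

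\subsection*{New results}
We show that such a $\delta$ exists.

\begin{theorem}\label{thm:main}
Every nontrivial element $w$ of a free group of any rank satisfies
\[
 |w|\ \ge\ \depth(w)^{1.001}.
\]
\end{theorem}

We have not optimized the exponent. Its best asymptotic value lies between $1.001$ and $1.4405$, and we do not determine it.

The next two corollaries improve linear bounds. The first improves the bound $n/(4g+b-1)-1$ of \cite[Theorem 1.1]{MP}. The second improves bounds of Hambly and Lyons \cite{HL} and of Lyons and Xu \cite{LX}.

\begin{corollary}\label{cor:surface}
Let $\Sigma$ be a compact orientable surface of genus $g$ with $b\ge1$ boundary components and nonabelian fundamental group. Every nontrivial element of $\gamma_n(\pi_1\Sigma)$ has self-intersection number at least $n^{1.001}/(4g+b-1)-1$.
\end{corollary}

\begin{corollary}\label{cor:signature}
Two distinct non-backtracking lattice paths in $\mathbb Z^r$ that start at the origin and have length at most $L$ differ in some iterated integral of order at most $(2L)^{1000/1001}$.
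\end{corollary}

\subsection*{The method}
We borrow the key idea of Burkhart's proof of the Erd\H{o}s--Gy\'arf\'as conjecture for Cayley graphs of odd order \cite{Bu}. He climbs a tower of abelian covers with the following device. If the two loops of a figure-eight give commuting group elements, then their commutator closes up in the cover and has controlled length. Burkhart uses this to construct cycles. We use it in covers of large girth, to rule out figure-eights.

Our figure-eights live in a graph whose vertices are algebraic curves. We follow a shortest counterexample $w$ up the tower of abelian covers $F/\gamma_{2D}\to F/\gamma_D$, for $D=1,2,4,\dots$, and measure how much each cover contributes to the depth of $w$. A large contribution forces part of the path of $w$ onto a few curves of low degree, by a Cayley--Bacharach argument. The stabilizer of such a curve is abelian, so the figure-eight device shows that the graph of curves is a union of cycles. That part of the path is then periodic with few interruptions, and this is incompatible with a large contribution. A separate elementary argument handles the top of the tower.

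\section{Tools}

A word involves only finitely many letters, and retracting onto them does not decrease its depth. So we assume that $F$ has finite rank. A \emph{letter} is a basis element or its inverse.

\subsection{Polynomial functions}
Let $I$ be the augmentation ideal of $\CC F$. For $\xi\in\CC F$ put $v(\xi)=\sup\{j:\xi\in I^j\}$. By Magnus's theorem, $\gamma_d=F\cap(1+I^d)$ \cite[Chapter 5]{MKS}. Hence
\[
 G_d:=F/\gamma_d\quad\text{embeds in the finite-dimensional algebra}\quad A_d:=\CC F/I^d .
\]
The group $F$ acts on $A_d$ by right multiplication, which is linear.

We extend every function $P\colon F\to\CC$ linearly to $\CC F$. Its \emph{weight} is the least $j\geq 0$ with $P(I^{j+1})=0$, or $\infty$ if there is none. This is the usual degree of a polynomial map on a group \cite{Pa}; we reserve the word ``degree'' for polynomials and curves in vector spaces. Functions on $G_d$ or $A_d$ are also regarded as functions on $F$. We use three facts.
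\begin{itemize}
\item For an integer $t\ge 0$, we have $v(\xi)\le t$ if and only if $P(\xi)\neq0$ for some $P$ of weight at most $t$.
\item The weight of a pointwise product is at most the sum of the weights. Indeed, the algebra map $g\mapsto g\otimes g$ sends $I$ into $I\otimes\CC F+\CC F\otimes I$, so it sends $I^m$ into $\sum_{i+j=m}I^i\otimes I^j$.
\item An affine function on $A_d$ has weight at most $d-1$. So a polynomial of degree $j$ on $A_d$ has weight at most $j(d-1)$.
\end{itemize}

\subsection{Curves}
A \emph{curve} in a complex affine space is a finite union of irreducible Zariski-closed sets of dimension one, called its components. Its degree is the sum of the degrees of their projective closures. We use the following standard facts about a curve $Z$ and an irreducible curve $C$.
\begin{enumerate}
\item[(C1)] If $q\notin Z$, then some polynomial of degree at most $\deg Z$ vanishes on $Z$ but not at $q$.
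\item[(C2)] If $C$ is not a component of $Z$, then $|C\cap Z|\le\deg C\cdot\deg Z$.
\item[(C3)] An affine function that is nonconstant on $C$ takes each value at most $\deg C$ times on $C$.
\end{enumerate}

For a finite set $S\subset\mathbb P^r(\CC)$, let $h_S$ be its Hilbert function and put $\delta_S(j)=h_S(j)-h_S(j-1)$. These numbers are nonnegative and sum to $|S|$. Macaulay's growth theorem implies that
\begin{equation}\label{eq:mac}
 \delta_S(j)\le j\quad\Longrightarrow\quad \delta_S(j+1)\le\delta_S(j).
\end{equation}
We also need the following theorem of Bigatti, Geramita and Migliore \cite[Lemma 1.4, Proposition 1.6 and Theorem 3.6]{BGM}. Both results are surveyed in \cite[\S2 and Theorem 5.3]{Mi}.

\begin{theorem}[\cite{BGM}]\label{thm:BGM}
Suppose that $\delta_S(d)=\delta_S(d+1)=s$ with $1\le s\le d$. Then the ideal generated by the forms of degree at most $d$ vanishing on $S$ is saturated and $d$-regular. It defines a scheme of dimension one and degree $s$, which may have isolated points.
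\end{theorem}

A finite subset $S$ of an affine space has the \emph{Cayley--Bacharach property} $\mathrm{CB}(\kappa)$ if no polynomial of degree at most $\kappa$ is nonzero at exactly one point of $S$. Taking products of affine functions shows that a nonempty set with this property has more than $\kappa$ points.

\begin{lemma}\label{lem:CB}
Let $\kappa$ be a positive integer. If $S\neq\emptyset$ satisfies $\mathrm{CB}(\kappa)$ and $100|S|\le\kappa^2$, then $S$ lies on a curve of degree at most $4|S|/\kappa$.
\end{lemma}

\begin{proof}
Note that $\kappa\ge10$, and put $\sigma=4|S|/\kappa\le\kappa/25$. The hypothesis gives $h_S(\kappa)<|S|$. By \eqref{eq:mac}, it follows that $\delta_S(j)>0$ for $0\le j\le\kappa$.

The interval $[\kappa/4,\kappa/2+1]$ contains at least $\kappa/4$ integers. So one of them, $j_0$, satisfies $\delta_S(j_0)\le\sigma\le j_0$. By \eqref{eq:mac}, $\delta_S$ is nonincreasing from $j_0$ on. Since $j_0+\sigma+1\le\kappa$, there is a $d\in[j_0,j_0+\sigma]$ with $1\le\delta_S(d)=\delta_S(d+1)\le\sigma\le d$.

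Let $V\supseteq S$ be the scheme given by Theorem \ref{thm:BGM}. Regularity gives $H^1(\mathcal I_V(d))=0$, so every section of $\mathcal O_V(d)$ is the restriction of a form of degree $d$. If a point of $S$ were isolated in $V$, some such form would be nonzero at that point and zero on the rest of $S$. This contradicts $\mathrm{CB}(\kappa)$. Hence $S$ lies on the one-dimensional components of $V$, whose total degree is at most $\sigma$.
\end{proof}

For $u\in F$ and $z\in\CC$, define $u^z=\sum_j\binom zj(u-1)^j\in A_N$. If $u\in\gamma_D$, this is a polynomial in $z$ of degree less than $N/D$.

\begin{lemma}[Stabilizers of curves are abelian]\label{lem:stab}
Let $C\subseteq A_N$ be an irreducible curve containing a point $q\in G_N$. Suppose that $Cu=C$ for some $u\in F\setminus\gamma_N$. Then $C=\{qu^z:z\in\CC\}$, and there is an affine function $f$ on $A_N$, of weight at most $\depth(u)$, with $f(qu^z)=z$. If also $Cu'=C$ with $u'\in F$, then $[u,u']\in\gamma_N$.
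\end{lemma}

\begin{proof}
Let $d=\depth(u)<N$. In $A_{d+1}$ we have $qu^z=q+zq(u-1)$ and $q(u-1)\ne0$. This gives $f$, as the pullback of an affine function on $A_{d+1}$. It follows that $\{qu^z:z\in\CC\}$ is a closed irreducible curve. It shares with $C$ the infinitely many points with $z\in\mathbb Z$, so it equals $C$. If $Cu'=C$, then $qu'=qu^z$ for some $z$. So $u'=u^z$ in $A_N$, and this element commutes with $u$.
\end{proof}

\subsection{Graphs}
Graphs may have loops and multiple edges. A \emph{dart} is an oriented edge, and the degree of a vertex is the number of darts leaving it. If $F$ acts on a set on the right, its Schreier graph has a dart $(p,a)$ from $p$ to $pa$ for each point $p$ and each letter $a$. The reverse dart is $(pa,a^{-1})$.

A finite connected graph of minimum degree at least two is either a cycle or contains one of the following: a figure-eight (two cycles with exactly one common vertex), a dumbbell (two disjoint cycles joined by a path), or a theta graph (three internally disjoint paths with the same two ends).

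\begin{lemma}[Figure-eight lemma]\label{lem:eight}
Let $K$ be a finite connected subgraph of a Schreier graph of $F$, with $E$ edges and minimum degree at least two. If $K$ is not a cycle, then some vertex of $K$ is fixed by elements $u_1,u_2\in F$ with $[u_1,u_2]\ne1$ and $|[u_1,u_2]|\le4E$.
\end{lemma}

\begin{proof}
In each of the three subgraphs above, the fundamental group at a branch vertex has a basis of two loops of total length at most $2E$. Non-backtracking walks have reduced labels, so this fundamental group embeds in $F$. Take $u_1,u_2$ to be the labels of the two loops.
\end{proof}

\begin{lemma}\label{lem:branch}
A finite graph with $E$ edges, minimum degree at least two and girth at least $g>0$ has at most $16(E/g)^2$ vertices of degree at least three.
\end{lemma}

\begin{proof}
Regard the edges as unit intervals. Choose a maximal set of points, called centers, at pairwise distances at least $g/4$. The open balls of radius $g/8$ about the centers are disjoint, and each has total length at least $g/4$. So there are at most $4E/g$ centers. Every vertex is at distance less than $g/4$ from a center.

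Suppose that $b$ vertices of degree at least three lie at distance less than $g/4$ from a given center. The open ball of radius $g/2$ about that center is a tree, and the graph has no leaves. So every sphere about it of radius between $g/4$ and $g/2$ has at least $b$ points. Thus $bg/4\le E$.
\end{proof}

\section{A shortest counterexample and its flows}

Put $\theta=1.001$. Suppose that Theorem \ref{thm:main} is false, and fix a shortest counterexample $w=a_1\cdots a_L$. Put
\[
 n=\depth(w),\qquad T=L^{1/\theta}<n .
\]
Then $n\ge2$, so $L\ge4$. By minimality $w$ is cyclically reduced, and
\begin{equation}\label{eq:girth}
 |u|\ge\min(L,d^\theta)\qquad\text{for all $d\ge 1$ and all }u\in\gamma_d\setminus\{1\}.
\end{equation}
Let $\Gamma_d$ be the Schreier graph of $F$ acting on $G_d$. For $d\le T$ it has girth at least $d^\theta$. Hence a closed walk in $\Gamma_d$ with a cyclically reduced label of length $\ell$ visits each vertex at most $\ell/d^\theta$ times. Here and below, visits are counted by positions modulo $\ell$.

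Let $w_i=a_1\cdots a_i$. For $d\le n$, the word $w$ traces a closed walk in $\Gamma_d$. View a vertex $p$ of $\Gamma_d$ as a coset of $\gamma_d$, and define the \emph{flow} along the dart $(p,a)$ by
\[
 \varphi_d(p,a)=\sum_{\substack{0\le i<L\\ w_i\in p,\ a_{i+1}=a}}w_i\ -\sum_{\substack{0<i\le L\\ w_i\in p,\ a_i=a^{-1}}}w_i\ \in\ \CC F .
\]
This is the part of a Fox derivative of $w$ that is supported on $p$. The definition gives
\begin{align}
 \varphi_d(pa,a^{-1})&=-\varphi_d(p,a)\,a,\label{eq:reverse}\\
 \sum_a\varphi_d(p,a)&\in\{0,\,1-w\}\subseteq I^n,\label{eq:kirchhoff}\\
 \varphi_d(p,a)&=\sum_{q\in G_{d'},\ q\subseteq p}\varphi_{d'}(q,a)\qquad(d\le d'\le n).\label{eq:refine}
\end{align}

Let $m(e)$ be the number of terms of $\varphi_d(e)$. It is the number of times $w$ crosses the edge of $e$, in either direction. So these numbers, taken once for each edge, sum to $L$. Since $w$ is cyclically reduced, the terms of $\varphi_d(p,a)$ come from distinct visits to $p$. Each visit to $p$ contributes to two darts at $p$. Therefore
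\begin{equation}\label{eq:mult}
 m(p,a)\le L/d^\theta,\qquad \sum_a m(p,a)\le 2L/d^\theta\qquad(d\le T).
\end{equation}

Define
\[
 \nu(d)=\min\{v(\varphi_d(e)) : e\text{ is a dart of }\Gamma_d\}.
\]
By \eqref{eq:refine}, $\nu$ is nonincreasing. Fox's formula reads $w-1=\sum_x\varphi_1(1,x)(x-1)$, where $x$ runs over the basis. The elements $x-1$ freely generate $I$ as a left $\CC F$-module \cite{Fox}, so $I^{j+1}=\bigoplus_xI^j(x-1)$. Together with \eqref{eq:reverse}, this gives
\begin{equation}\label{eq:nu1}
 \nu(1)=n-1 .
\end{equation}
We will bound $\nu(1)$ with the following two estimates. In both, $D$ is a positive integer and $M=L/D^\theta$.

\begin{proposition}\label{prop:top}
If $M\ge3$, then $\nu(D)\le\frac56DM-D$.
\end{proposition}

\begin{proposition}\label{prop:step}
If $M\ge2^{200}$, then $\nu(D)-\nu(2D)\le15\,DM^{12/13}$.
\end{proposition}

\section{The top of the tower: proof of Proposition \ref{prop:top}}

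Put $\Lambda=DM$. Let $H$ be the least positive integer with $H^\theta>L/3$, so that $D<H\le n$. By \eqref{eq:girth}, $\Gamma_H$ has girth greater than $L/3$.

Some edge of $\Gamma_H$ is crossed by $w$ more often in one direction than in the other. This also follows from the girth inequality for commutator subgroups in \cite[\S4]{ET}; here is a direct proof. Suppose it fails. Then every edge used by $w$ is used at least twice, so $w$ traces a subgraph with at most $L/2$ edges. This subgraph has minimum degree at least two. It is not a cycle, since a non-backtracking walk goes around a cycle in one direction. So it contains a figure-eight, a dumbbell or a theta graph. The number of edges of each of these is at least $3/2$ times its girth, hence more than $L/2$. This is a contradiction.

Let $e$ be a dart of $\Gamma_D$ under such an edge. From the signed terms $\pm w_i$ of $\varphi_D(e)$, repeatedly delete two terms with opposite signs and the same image in $G_H$. A nonempty set $X_0$ of at most $M$ terms remains. Terms of $X_0$ with the same image in $G_H$ have the same sign. For $X\subseteq X_0$ and a function $Q$ on $G_H$, write $Q(X)$ for the signed sum of $Q$ over $X$. Then $Q(X_0)=Q(\varphi_D(e))$. Call $X$ \emph{balanced} if its signs sum to zero.

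\smallskip
\noindent\textbf{Claim.} \emph{If $X\subseteq X_0$ is balanced and $m=|X|>0$, then $Q(X)\ne0$ for some function $Q$ on $G_H$ of weight at most $\Lambda(\frac56-\frac1m)$.}
\smallskip

We use induction on the even number $m$. The terms of $X$ do not all have the same image in $G_H$. Let $d<H$ be the largest integer such that they all have the same image in $G_d$. Then $d^\theta\le L/3$ by the choice of $H$, and $d^\theta\le L/m$ by \eqref{eq:mult}. Put $\mu=\max(m,3)\le M$. We obtain
\[
 d\le(L/\mu)^{1/\theta}=D(M/\mu)^{1/\theta}\le\Lambda/\mu .
\]
Choose an affine function $f$ on $A_{d+1}$ that takes $s\ge2$ values on the prefixes occurring in $X$. It has weight at most $d$, and its level sets partition $X$.

Suppose first that some level set is not balanced. The values of $f$ on the positive terms and on the negative terms then form two different multisets of size $m/2$. By Newton's identities, as in the classical bound for the Prouhet--Tarry--Escott problem, some power $Q=f^j$ with $j\le m/2$ has $Q(X)\ne0$. Its weight is at most $md/2$. This is at most $\Lambda/3$ if $m=2$, and at most $\Lambda/2$ if $m\ge4$. Both bounds suffice.

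Suppose now that every level set is balanced. Let $X'$ be a smallest one, of size $m'\le m/s$. Take the function that induction gives for $X'$, and multiply it by $f-c$ for each of the $s-1$ values $c$ taken on the other level sets. The product $Q$ has $Q(X)=Q(X')\ne0$. The added weight is at most
\[
 (s-1)d\le\Bigl(\frac m{m'}-1\Bigr)\frac\Lambda m=\Lambda\Bigl(\frac1{m'}-\frac1m\Bigr).
\]
This proves the claim.

If $X_0$ is balanced, the claim gives $\nu(D)\le\Lambda(\frac56-\frac1M)=\frac56DM-D$. If it is not, the constant function shows that $\nu(D)=0$, and the same bound holds. \qed

\section{One abelian cover: proof of Proposition \ref{prop:step}}

Set
\[
 J=\lceil M^{1/13}\rceil,\qquad N=JD,\qquad k=\frac{5M}J,\qquad W=3kD,\qquad \kappa=\Bigl\lfloor\frac{W}{N}\Bigr\rfloor=\Bigl\lfloor\frac{15M}{J^2}\Bigr\rfloor .
\]
Since $M\ge2^{200}$, we have $J\ge2^{15}$ and $J^{13}\le2M$. It follows that
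\begin{equation}\label{eq:par}
 2D\le N\le T,\qquad k\ge2J^{12},\qquad \kappa\ge14M/J^2,\qquad \kappa^2\ge100M .
\end{equation}
Put $t=\nu(2D)$, so that $t<n$. As $W\le15DM^{12/13}$, it suffices to derive a contradiction from the assumption
\begin{equation}\label{eq:assume}
 \nu(D)>t+W .
\end{equation}

\subsection*{Step 1. Visible darts lie on curves}
Call a dart $(q,a)$ of $\Gamma_N$ \emph{visible} if $v(\varphi_N(q,a))\le t$. By \eqref{eq:reverse}, the reverse of a visible dart is visible. By \eqref{eq:kirchhoff} and $t<n$,
\begin{equation}\label{eq:noleaf}
 \text{no vertex of $\Gamma_N$ has exactly one visible dart leaving it.}
\end{equation}
For a dart $e=(p,a)$ of $\Gamma_D$, put
\[
 S_e=\{q\in G_N:\ q\subseteq p\text{ and }(q,a)\text{ is visible}\}.
\]
Then $|S_e|\le m(e)\le M$. The set $S_e$ lies in the affine subspace $A_N(p)$ of $A_N$, defined as the preimage of $p$ under $A_N\to A_D$.

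Let $P$ be a function on $F$ of weight at most $t$, and let $Q$ be a function on $G_N$ of weight at most $W$. By \eqref{eq:assume}, $(PQ)(\varphi_D(e))=0$. Expand this by \eqref{eq:refine}. The function $Q$ is constant on each coset of $\gamma_N$, and $P$ kills the flow along every dart that is not visible. So
\begin{equation}\label{eq:star}
 \sum_{q\in S_e}Q(q)\,P(\varphi_N(q,a))=0 .
\end{equation}
For each $q\in S_e$ we can choose $P$ with $P(\varphi_N(q,a))\ne0$. Hence
\begin{equation}\label{eq:CB}
 \text{no function on $G_N$ of weight at most $W$ is nonzero at exactly one point of $S_e$.}
\end{equation}
In particular, $S_e$ satisfies $\mathrm{CB}(\kappa)$.

By Lemma \ref{lem:CB}, $S_e$ lies on a curve $Z_e\subseteq A_N(p)$ of degree at most $4m(e)/\kappa$. We take $Z_e=\emptyset$ if $S_e=\emptyset$. After deleting redundant components, every component has a \emph{private point}, that is, a point of $S_e$ lying on no other component of $Z_e$. If $\bar e$ is the reverse of $e$, then $S_{\bar e}=S_ea$. So we can, and do, make these choices with $Z_{\bar e}=Z_ea$. By \eqref{eq:mult} and \eqref{eq:par},
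\begin{equation}\label{eq:deg}
 \sum_a\deg Z_{(p,a)}\le 8M/\kappa\le J^2\qquad\text{for every }p\in G_D .
\end{equation}

\subsection*{Step 2. Moving components exist and have many points}
Call an irreducible curve in $A_N$ \emph{moving} if its image in $A_{2D}$ is not a single point. This property is preserved by the action of $F$.

\smallskip
\emph{Some $Z_e$ has a moving component.} Choose a dart $(p',a)$ of $\Gamma_{2D}$ and a function $P$ of weight at most $t$ with $P(\varphi_{2D}(p',a))\ne0$. Let $e$ be the image of this dart in $\Gamma_D$. Suppose that $Z_e$ has no moving component. By \eqref{eq:deg}, the image of $S_e$ in $G_{2D}$ then has at most $J^2$ points. Take a polynomial $Q$ on $A_{2D}$, of degree at most $J^2$, that equals $1$ at $p'$ and vanishes at the other points of this image. Its weight is at most $2DJ^2\le W$. By \eqref{eq:refine}, the sum in \eqref{eq:star} equals $P(\varphi_{2D}(p',a))\neq0$, a contradiction.

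\smallskip
\emph{Every moving component $C$ of $Z_e$ has at least $k$ private points.} Suppose it has fewer, and let $q$ be one of them. Let $f$ be an affine function on $A_{2D}$ whose pullback is nonconstant on $C$. Multiply together the following functions:
\begin{itemize}
\item a polynomial on $A_N$ of degree at most $J^2$ that vanishes on the other components of $Z_e$ but not at $q$, given by (C1);
\item the function $f-f(q')$, for each private point $q'$ of $C$ with $f(q')\ne f(q)$;
\item an affine function on $A_N$ that vanishes at $q'$ but not at $q$, for each private point $q'\neq q$ of $C$ with $f(q')=f(q)$. By (C3) there are at most $J^2$ such points.
\end{itemize}
The product is nonzero at $q$ and zero on the rest of $S_e$. Its weight is at most $J^3D+2kD+J^3D\le W$. This contradicts \eqref{eq:CB}.

\subsection*{Step 3. The moving components form cycles}
Consider the Schreier graph of $F$ acting on the irreducible curves in $A_N$. Let $\mathcal K$ be the subgraph formed by the darts $(C,a)$ such that $C$ is a moving component of $Z_{(p,a)}$ for some $p$. The curve $C$ determines $p$, since $C\subseteq A_N(p)$. This set of darts is closed under reversal, since $Z_{\bar e}=Z_ea$.

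By Step 2, $\mathcal K$ is nonempty, and $Z_e$ has at most $m(e)/k$ moving components. So the number of edges of $\mathcal K$ is at most
\begin{equation}\label{eq:edges}
 L/k=JD^\theta/5 .
\end{equation}

The graph $\mathcal K$ has minimum degree at least two. Indeed, let $(C,a)$ be a dart of $\mathcal K$. The curve $C$ contains at least $k>J^4$ points of $S_{(p,a)}$. By \eqref{eq:noleaf}, all of them lie on $\bigcup_{b\ne a}Z_{(p,b)}$. By (C2) and \eqref{eq:deg}, $C$ is a component of $Z_{(p,b)}$ for some $b\ne a$.

Suppose that a connected component of $\mathcal K$ is not a cycle. Lemma \ref{lem:eight} gives a vertex $C$ fixed by elements $u_1,u_2$ whose commutator is nontrivial and has length at most $\frac45JD^\theta<N^\theta$. The curve $C$ contains a point of $G_N$, so $[u_1,u_2]\in\gamma_N$. This follows from Lemma \ref{lem:stab} if $u_1\notin\gamma_N$, and it is clear otherwise. As $N^\theta\le L$, we have contradicted \eqref{eq:girth}. Hence \emph{every connected component of $\mathcal K$ is a cycle.}

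Fix one of these cycles. Write its vertices as $C_0,C_1,\dots,C_\ell=C_0$ and its successive darts as $(C_{i-1},b_i)$, with indices modulo $\ell$. Let $C_i\subseteq A_N(p_i)$. The word $u=b_1\cdots b_\ell$ is cyclically reduced, and $\ell\le JD^\theta/5$ by \eqref{eq:edges}. It labels the closed walk $p_0,\dots,p_\ell$ in $\Gamma_D$, so $u\in\gamma_D$. By \eqref{eq:girth}, $u\notin\gamma_N$.

\subsection*{Step 4. The flow along the cycle is rarely interrupted}
Call a pair $(i,q)$, with $1\le i\le\ell$ and $q\in C_i\cap G_N$, an \emph{interruption} if some dart $(q,b)$ with $b\notin\{b_i^{-1},b_{i+1}\}$ is visible. If $(i,q)$ is not an interruption, then \eqref{eq:kirchhoff} and \eqref{eq:reverse} give
\begin{equation}\label{eq:transport}
 \varphi_N(q,b_{i+1})\equiv\varphi_N(qb_i^{-1},b_i)\,b_i\pmod{I^{t+1}} .
\end{equation}
We show that \emph{there are at most $J^9/60$ interruptions.}

Fix $i$. The vertex $C_i$ has degree two in $\mathcal K$. So it is not a component of $Z_{(p_i,b)}$ for any $b\notin\{b_i^{-1},b_{i+1}\}$. By (C2) and \eqref{eq:deg}, at most $J^4$ interruptions have index $i$.

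It remains to count the indices that occur. Let $\Theta$ be the subgraph of $\Gamma_D$ formed by the darts $e$ with $S_e\ne\emptyset$. It has girth at least $D^\theta$, and it has minimum degree at least two by \eqref{eq:noleaf}. Each of its darts has $m(e)\ge|S_e|>\kappa$, so it has at most $L/\kappa\le J^2D^\theta/14$ edges. By Lemma \ref{lem:branch}, at most $J^4/12$ of its vertices have degree at least three.

If $(i,q)$ is an interruption, then $p_i$ is such a vertex. The closed walk $p_0,\dots,p_\ell$ visits each vertex at most $\ell/D^\theta\le J/5$ times. So at most $J^5/60$ indices occur, which proves the bound.

\subsection*{Step 5. The contradiction}
Let $e=(p_0,b_1)$. Among the private points of the component $C_0$ of $Z_e$, choose $q_0$ to minimize
\[
 t'=v(\varphi_N(q_0,b_1)).
\]
Then $t'\le t$. Choose $P$ of weight at most $t'$ with $P(\varphi_N(q_0,b_1))\ne0$.

Put $q_z=q_0u^z$. By Lemma \ref{lem:stab}, $z\mapsto q_z$ is a bijection from $\CC$ to $C_0$, and $f(q_z)=z$ for an affine function $f$ of weight at most $\depth(u)$. Since $C_0$ is moving, $\depth(u)<2D$. Since $u\in\gamma_D$, the map $z\mapsto q_z$ is polynomial of degree less than $J$.

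Call $z$ \emph{clean} if $q_z$ lies on no other component of $Z_e$. By (C2), at most $J^4$ values of $z$ are not clean. Define
\[
 \eta(z)=\begin{cases}P(\varphi_N(q_z,b_1))&\text{if $z$ is clean and }q_z\in G_N,\\ 0&\text{otherwise.}\end{cases}
\]
Then $\eta(0)\ne0$, and $\eta(z)=0$ unless $q_z$ is a private point.

Call $z$ a \emph{jump} if $\eta(z+1)\ne\eta(z)$. We claim that there are at most $J^9$ jumps. If $q_z\notin G_N$, then $q_{z+1}\notin G_N$, and $z$ is not a jump. Now suppose that $q_z\in G_N$, that $z$ and $z+1$ are clean, and that none of the pairs $(i,q_zb_1\cdots b_i)$ with $1\le i\le\ell$ is an interruption. Applying \eqref{eq:transport} for $i=1,\dots,\ell$ gives
\[
 \varphi_N(q_{z+1},b_1)\equiv\varphi_N(q_z,b_1)\,u\pmod{I^{t+1}} .
\]
Either $q_z$ is a private point or $(q_z,b_1)$ is not visible. In both cases $\varphi_N(q_z,b_1)\in I^{t'}$. Multiplication by $u$ therefore does not change it modulo $I^{t'+1}$, and $z$ is not a jump. Each interruption arises from only one value of $z$. So there are at most $2J^4+J^9/60\le J^9$ jumps.

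By (C1), choose a polynomial $R$ on $A_N$, of degree at most $J^2$, that vanishes on the other components of $Z_e$ but not at $q_0$. Put $c(z)=\eta(z)R(q_z)$. This function is finitely supported, and $c(0)\ne0$.

Write $\nabla c(z)=c(z+1)-c(z)$ and $h=J^3$. The polynomial $z\mapsto R(q_z)$ has degree less than $h$. Hence $\nabla^hc(z)=0$ unless one of $z,z+1,\dots,z+h-1$ is a jump. So $\nabla^hc$ is supported on at most $J^{12}$ points. It is not zero, because $\nabla$ is injective on finitely supported functions on $\CC$.

By interpolation, some polynomial $\rho_0$ of degree less than $J^{12}$ has $\sum_z\rho_0(z)\nabla^hc(z)\ne0$. Summation by parts gives a polynomial $\rho$, a linear combination of translates of $\rho_0$, with
\[
 \deg\rho<J^{12},\qquad \sum_z\rho(z)\,c(z)\ne0 .
\]
The function $Q=R\cdot\rho(f)$ has weight at most $J^3D+2J^{12}D\le W$. It vanishes at every point of $S_e$ that is not a private point of $C_0$. Therefore
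\[
 \sum_{q\in S_e}Q(q)\,P(\varphi_N(q,b_1))=\sum_z\rho(z)\,c(z)\ne0 .
\]
This contradicts \eqref{eq:star} and proves Proposition \ref{prop:step}. \qed

\section{Proofs of the theorem and its corollaries}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $T<2^{201}$, put $D_0=1$. Otherwise let $D_0$ be the power of two with $2^{200}\le T/D_0<2^{201}$. In both cases $L/D_0^\theta=(T/D_0)^\theta\ge3$. Proposition \ref{prop:top} and the inequality $2^{0.201}<1.15$ give
\[
 \nu(D_0)+1\le\tfrac56\,D_0(T/D_0)^\theta=\tfrac56\,T\,(T/D_0)^{0.001}<0.96\,T .
\]
Proposition \ref{prop:step} applies to every power of two $D<D_0$. Since $12\theta/13=0.924$, it gives
\[
 \nu(D)-\nu(2D)\le15\,T\,(D/T)^{0.076}.
\]
Sum this over all such $D$; the sum is empty if $D_0=1$. Using $2^{0.076}-1>1/20$, we get
\[
 \nu(1)-\nu(D_0)\le15\,T\sum_{j\ge1}2^{-0.076(200+j)}\le15\cdot20\cdot2^{-15}\,T<0.01\,T .
\]
By \eqref{eq:nu1}, $n=\nu(1)+1<0.97\,T$. This contradicts $T<n$.
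\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:surface}]
Malestein and Putman show that a curve with self-intersection number $i$ is represented, in a suitable free basis of $\pi_1\Sigma$, by a word of length at most $(4g+b-1)(i+1)$ \cite[\S2.1]{MP}. Apply Theorem \ref{thm:main} to this word.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:signature}]
The two paths correspond to distinct reduced words $u,u'$ in the free group on $x_1,\dots,x_r$. Their iterated integrals are the coefficients of their images under the homomorphism $x_i\mapsto\exp(X_i)$ into noncommutative power series. This homomorphism differs from the Magnus expansion by the substitution $X_i\mapsto\exp(X_i)-1$, which preserves the lowest-order term of every series. By Magnus's theorem, the images of $u$ and $u'$ first differ in order $\depth(u^{-1}u')$. This is at most $(2L)^{1/\theta}$ by Theorem \ref{thm:main}.
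\end{proof}

\end{document}
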